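\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsfonts}

\newcommand{\de}{\partial}
\newcommand{\db}{\overline{\partial}}
\newcommand{\ddbar}{\sqrt{-1}\de\db}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\Hess}{\mathrm{Hess}\,}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
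\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Blowup profile of the K\"ahler-Ricci flow]{The blowup profile of the K\"ahler-Ricci flow on K-semistable Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the leading order behavior of the normalized K\"ahler-Ricci flow on every K-semistable Fano manifold without K\"ahler-Einstein metrics, with no assumption on the singularities of the limit. For any initial metric, the potentials follow in time $\log t$ the geodesic ray of one canonical test configuration, which is characterized by the decay rate of an explicit volume integral. When the limit is smooth this is the balanced filtration of Haiden-Katzarkov-Kontsevich-Pandit and Ib\'a\~nez N\'u\~nez. We give an example with singular limit where it is not, so that the expected description of the flow by the balanced filtration fails in general.
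\end{abstract}

\maketitle

\section{Introduction}
Consider a Fano manifold $X$ of dimension $n$ and a K\"ahler form $\omega_0\in 2\pi c_1(X)$. The normalized K\"ahler-Ricci flow
\begin{equation}\label{flow1}
\frac{\de\omega_t}{\de t}=-\Ric(\omega_t)+\omega_t
\end{equation}
starting at $\omega_0$ exists for all $t\geq 0$ \cite{Ca}, and it diverges when $X$ has no K\"ahler-Einstein (KE) metric. Up to diffeomorphisms its behavior is now well understood: it converges to a K\"ahler-Ricci soliton on a possibly singular Fano variety $Y$ \cite{Bam, CW, CSW}.

Here we keep the complex manifold $X$ fixed, and ask how the metrics degenerate on it. This question was studied by Tosatti \cite{To}, who showed that along a sequence of times the potentials grow almost as fast as their supremum, and the volume forms tend to zero, away from a multiplier ideal subscheme (see also \cite{MT} for the continuity method). La Nave-Tian \cite{LT} conjectured that a divergent flow is asymptotic to a geodesic ray in the space of K\"ahler potentials, and a weak form of this was proved by Darvas-He \cite{DH}.

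If $X$ is K-unstable, the answer to leading order is contained in the work of Chen-Sun-Wang \cite{CSW}. The potentials agree up to $o(t)$ with the ray of a filtration of the anticanonical ring, and this filtration depends only on $X$ by Han-Li \cite{HL}. If $X$ is K-semistable, their filtration is trivial. In this case $Y$ is the K-polystable degeneration of $X$, but the test configuration from $X$ to $Y$ in \cite{CSW} comes from an abstract argument and is not canonical. Very recently Lam \cite{Lam}, building on Chen-Sun \cite{CS}, found the asymptotics of the flow up to a bounded error when $Y$ is smooth. They are given by the iterated balanced filtration, which was introduced by Haiden-Katzarkov-Kontsevich-Pandit \cite{HKKP} and Ib\'a\~nez N\'u\~nez \cite{IN} with the expectation that it governs geometric flows on semistable objects. It is defined for every K-semistable Fano variety.

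In this paper we find the leading term of the flow on all K-semistable Fano manifolds, and we show that in general it is not given by the balanced filtration.

The statement requires some notation. We write metrics $\phi$ on $-K_X$ additively, so that $e^{-\phi}$ is a volume form, and we let $\cH$ be the space of smooth metrics with $\ddbar\phi>0$. Let $\MA(\phi)$ and $m_\phi$ be the probability measures proportional to $(\ddbar\phi)^n$ and $e^{-\phi}$. The Ding functional is
$$D=L-E,\qquad L(\phi)=-\log\int_Xe^{-\phi},\qquad dE=\MA,$$
and the solution of \eqref{flow1} is $\omega_t=\ddbar\phi_t$, where
\begin{equation}\label{flow2}
\frac{\de\phi_t}{\de t}=\rho_t:=\log\frac{\MA(\phi_t)}{m_{\phi_t}}.
\end{equation}
Test configurations for $(X,-K_X)$ are always normal and ample. Each of them is given by a basis $Z_0,\dots,Z_N$ of some $H^0(X,-kK_X)$ and by weights $kb_0,\dots,kb_N$, which we allow to be rational. It determines up to a bounded term the ray
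\begin{equation}\label{ray}
\psi_s=\frac1k\log\sum_i e^{kb_is}|Z_i|^2,\qquad s\geq 0.
\end{equation}
We translate the $b_i$ so that the Duistermaat-Heckman measure has mean zero. Its standard deviation is the usual $L^2$ norm $\|\cX\|$ of the test configuration $\cX$. We define the {\em decay rate} $a(\cX)$ as the supremum of the numbers $a\geq0$ for which there are $\chi_s\in\cH$ with
$$\sup_X|\chi_s-\psi_s|=O(1),\qquad D(\chi_s)-\inf_{\cH}D=O(e^{-as})\qquad\text{as }s\to\infty,$$
and as zero if there are none. Both $\|\cX\|$ and $a(\cX)$ scale linearly with the weights.

\begin{thm}\label{main}
Let $X$ be a K-semistable Fano manifold with no K\"ahler-Einstein metric. Among the test configurations with $a(\cX)\geq1$ there is exactly one of least norm. It has $a(\cX)=1$, and its central fiber is the K-polystable degeneration $Y$ of $X$. If $Z_i,b_i$ describe this test configuration, then for every initial metric there is a constant $C$ such that the solution of \eqref{flow2} satisfies
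\begin{equation}\label{asym}
\sup_X\Big|\phi_t-\frac1k\log\sum_i t^{kb_i}|Z_i|^2\Big|\leq C(\log t)^{9/10}
\end{equation}
for all $t\geq2$.
\end{thm}

Together with \cite{CSW, HL}, this shows that on every Fano manifold without KE metrics the flow stays at sublinear distance, in the uniform norm, from a canonical algebraic geodesic ray. In this sense the conjecture of La Nave-Tian holds in general.

The decay rate can be computed without solving any differential equation. Let $\cX$ have central fiber $Y$, and choose the basis $Z_i$ so that the degeneration takes place in a Luna slice at $Y$ (see Section \ref{secmodel}). We will show that $\int_Xe^{-\psi_s}$ increases to a finite limit $v_\infty$, and that
\begin{equation}\label{period}
v_\infty-\int_X\Big(\sum_i e^{kb_is}|Z_i|^2\Big)^{-1/k}\asymp s^me^{-a(\cX)s}
\end{equation}
for some integer $m\geq0$, where $\asymp$ means that the ratio lies between two positive constants for large $s$. The number $a(\cX)$ is then positive and rational.

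Since $\rho_t$ and $L(\phi_t)$ are bounded, \eqref{asym} has the following immediate consequence.

\begin{cor}\label{cor}
In the setting of Theorem \ref{main}, put $\vp_t=\phi_t-\phi_0$ and $b=\max_ib_i>0$, and let $S$ be the common zero set of the $Z_i$ with $b_i=b$. Then $\sup_X\vp_t=(b+o(1))\log t$, and on each compact subset of $X\backslash S$ we have
$$\sup_X\vp_t-\vp_t\leq C(\log t)^{9/10}.$$
At every $x\in X$ we have $\omega_t^n/\omega_0^n=t^{-b(x)+o(1)}$, where $b(x)=\max\{b_i: Z_i(x)\neq0\}$.
\end{cor}

The estimate $-\vp_t+(1-\ve)\sup_X\vp_t\leq C$ of \cite{To} therefore holds at all times, locally uniformly outside a subvariety $S$ that depends neither on $\ve$ nor on $\omega_0$. For small $\ve$ it fails at every point of $S$.

When $Y$ is smooth, $a(\cX)$ is the order of vanishing of the deformation of $Y$ defined by $\cX$. The test configuration in Theorem \ref{main} is then the balanced filtration, in agreement with \cite{Lam}. When $Y$ is singular, the volume lost near its singularities can dominate in \eqref{period}, and this changes both the speed and the direction of the flow.

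\begin{thm}\label{example}
Let $X$ be the blowup along $\{t_0=t_1=0\}$ of the smooth eightfold
$$\{x_1^6+\dots+x_6^6+x_7^3+x_8^2+t_0^3x_1^3+t_0^6+t_1^6=0\}\subset\PP(1^8,2,3).$$
Then $X$ is a K-semistable Fano manifold whose K-polystable degeneration is singular. The test configuration of Theorem \ref{main} is obtained by scaling $(t_0,t_1)$ with weights $(\frac13,\frac15)$, while the balanced filtration has weights $(\frac13,\frac16)$. In particular they are not proportional, and $\sup_X\vp_t=(\frac95+o(1))\log t$, whereas the balanced filtration would give the coefficient $\frac{11}{6}$.
\end{thm}

The main difficulty in proving Theorem \ref{main} is that the Kuranishi theory used in \cite{CS, Lam} is not available at a singular KE metric. We replace it by a two-sided comparison between $D-\inf D$ and the left hand side of \eqref{period}, which we obtain in Section \ref{secding} by varying the reference metric in Aubin's continuity method \cite{Au}. In Section \ref{secmain} we find the ray along which the volume integral converges fastest, in the spirit of Kempf's theorem \cite{Ke}, and we use convexity to show that the flow follows it. The example is worked out in Section \ref{secex}.

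Our method does not reach the lower order terms, which are known from \cite{Lam} when $Y$ is smooth. The exponent $9/10$ has no special meaning, and we expect that the error in \eqref{asym} is $O(\log\log t)$.

\section{A finite-dimensional model}\label{secmodel}
Until Section \ref{secex}, $X$ is as in Theorem \ref{main}, and $C,c$ are positive constants that may change from line to line. We begin with the known results that we use.

The Ding functional is bounded below \cite{Li}, and we normalize $E$ so that $\inf D=0$. Along the flow, $\rho_t$ and the scalar curvature are bounded by Perelman's estimates \cite{ST}, and there is a uniform Sobolev inequality \cite{Zh}.

By \cite{Bam, CW, CSW} the flow converges to a KE metric on a klt Fano variety $Y$, which is the unique K-polystable degeneration of $X$ \cite{LWX2}. More precisely, for a suitable $k$, embed $X$ in $\PP^N$ by an $L^2$-orthonormal basis of $H^0(X,-kK_X)$ at time $t$. Then the images converge to $Y$ in the Hilbert scheme modulo $U(N+1)$, and the difference between $\phi_t$ and the induced Fubini-Study metric has bounded oscillation. The Sobolev inequality holds on $Y$, and the set where the curvature radius of $Y$ is less than $\delta$ has volume $O(\delta^{7/2})$. Hence there are cutoff functions $\beta_j\in C_c^\infty(Y_\reg)$ with $0\leq\beta_j\leq1$, $\beta_j\to1$ and
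\begin{equation}\label{cutoff}
\int_Y\left(|\nabla\beta_j|^2+|\Delta\beta_j|\right)^{3/2}\to0.
\end{equation}

By \cite{BBEGZ, Be1}, the KE metrics on $Y$ are exactly the minimizers of its Ding functional among bounded psh metrics, and they form one orbit of the reductive group $G=\Aut^0(Y)$. The natural action on $H^0(Y,-kK_Y)$ embeds $G$ in $GL(N+1)$, and $K=G\cap U(N+1)$ is a maximal compact subgroup. We write $\g$ for the Lie algebra of $G$, and $\p\subset\g$ for its Hermitian elements.

\subsection*{Slices}
Fix a large degree $d$, let $I$ be the space of forms of degree $d$ that vanish on $Y$, and let $I'$ be a $G$-invariant complement. Near $Y$, the Hilbert scheme lies in the chart $\mathbb{H}=\mathrm{Hom}(I,I')$ of a Grassmannian. Let $\mathbb{T}\subset\mathbb{H}$ be the tangent space to the $GL(N+1)$-orbit of $Y$.

By a {\em slice} we mean a $G$-module $\cN$, an equivariant polynomial map $j:\cN\to\mathbb{H}$ and a point $u_0\in\cN$ with the following properties: $j(0)=0$, the map $dj_0:\cN\to\mathbb{H}/\mathbb{T}$ is injective, $0$ lies in $\Sigma=\overline{Gu_0}$, and $j(u_0)$ is the image of $X$ under a basis $Z$ of $H^0(X,-kK_X)$. We write $X_u\subset\PP^N$ for the scheme defined by $u\in\Sigma$, and we fix a $K$-invariant Hermitian norm on $\cN$. To a point $y=Kg$ of the symmetric space $M=K\backslash G$ we associate
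$$\psi_y=\frac1k\log|gZ|^2\in\cH,\qquad u=gu_0.$$
Here $u$ is defined up to $K$, and $g$ identifies $X$ with $X_u$. We let $\psi_Y$ be the corresponding Fubini-Study metric on $-K_Y$, and we often write $\psi$ for $\psi_y$.

The following argument is of the kind used in \cite{Do, CSW}.

\begin{lemma}\label{slice}
Given a solution of \eqref{flow2}, there are a slice and points $y_t\in M$, for $t$ large, such that $u_t\to0$ and $\phi_t-\psi_{y_t}$ has bounded oscillation.
\end{lemma}
\begin{proof}
Let $\cN\subset\mathbb{H}$ be an invariant complement of $\mathbb{T}$, and let $\mathfrak{m}\subset\mathfrak{gl}(N+1)$ be a complement of $\g\oplus\C\,\mathrm{Id}$. We can choose the orthonormal bases smoothly in $t$ so that the images of $X$ converge to $Y$. By the inverse function theorem these images have the form $e^{\zeta_t}u_t$, with $\zeta_t\in\mathfrak{m}$ and $u_t\in\cN$ tending to zero. Thus $u_t=g_tu_{t_0}$ for a smooth path $g_t$ in $GL(N+1)$ with $g_{t_0}=\mathrm{Id}$. For small $u\in\cN$ the infinitesimal action at $u$ gives an isomorphism $\mathfrak{m}\to\mathbb{H}/\cN$, while $\g\cdot u\subset\cN$. Since $\dot u_t\in\cN$, we get $\dot g_tg_t^{-1}\in\g\oplus\C\,\mathrm{Id}$. So $g_t\in G$ up to scalars, and we take $u_{t_0}$ as base point.
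\end{proof}

We now fix any slice. Let $\omega_{\FS}=\frac1k\ddbar\log|Z|^2$ on $\PP^N$. An element $\eta\in\g$ is a holomorphic vector field on $\PP^N$, and the function $h_\eta=\langle\eta Z,Z\rangle/(k|Z|^2)$ satisfies $\db h_\eta=\langle\eta,\cdot\rangle_{\FS}$. Since the Futaki invariant of $Y$ vanishes, $\int_Yh_\eta\MA(\psi_Y)=0$. We give $\p$ the norm
$$|\xi|^2=\int_Yh_\xi^2\,\MA(\psi_Y).$$
It is $K$-invariant, and $|\xi|^2$ is rational on cocharacters by the equivariant Riemann-Roch theorem. It makes $M$ a Hadamard manifold, with distance $d_M$ and geodesics $Ke^{s\xi/2}g$. Along such a geodesic $\dot\psi=h_\xi$, $\ddot\psi=|\xi|^2_{\FS}$, and $|u|^2$ is convex.

We call a ray {\em contracting} if $u\to0$ along it, and {\em rational} if $\xi$ has rational eigenvalues. A rational contracting ray is of the form \eqref{ray}, for a test configuration with central fiber $Y$ and norm $|\xi|$. By the Hilbert-Mumford criterion, and because $G=KP$ for any parabolic subgroup $P$, every point of $M$ is the origin of a rational contracting ray whose direction lies in one fixed $K$-orbit in $\p$.

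For $P\in I$, the form $P_u=P+j(u)P$ vanishes on $X_u$. Differentiating in the direction $\eta\in\g$ gives
\begin{equation}\label{normal}
dP_u(\eta)=-dj_u(\eta\cdot u)P\qquad\text{on }X_u.
\end{equation}
The left hand side depends only on the component $\eta^\perp$ of $\eta$ normal to $X_u$. It follows that $|\eta\cdot u|\leq C\|\eta^\perp\|_{L^2}$ for small $u$.

\begin{lemma}\label{cont}
After multiplying the basis $Z$ by a constant, the following hold.
\begin{itemize}
\item[(a)] The measures $e^{-\psi_y}$ extend to a weakly continuous family of measures on $X_u$, $u\in\Sigma$. As $u\to0$ they converge smoothly over $Y_\reg$ to $e^{-\psi_Y}$, which we normalize to have mass one.
\item[(b)] $E(\psi_y)$ has a limit as $u\to0$. We use it to normalize $E_Y(\psi_Y)$, and thus the Ding functional $D_Y$ of $Y$.
\item[(c)] Suppose that $u_i\to0$ and that $\chi_i=\psi_{y_i}+v_i$ are psh with $|v_i|\leq C$. Then a subsequence of $v_i$ converges in $L^1_{\mathrm{loc}}(Y_\reg)$ to some $v$, and $D_Y(\psi_Y+v)\leq\liminf D(\chi_i)$.
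\item[(d)] $\min D_Y=0$.
\end{itemize}
\end{lemma}
\begin{proof}
Every $X_u$ degenerates to $Y$, so it is normal. It is also the special fiber of a family over a smooth curve with general fiber $X$, and so $-kK_{X_u}\sim\mathcal{O}(1)$. By Koll\'ar's numerical criterion \cite[Chapter 5]{Ko}, the family over $\Sigma$ is $\mathbb{Q}$-Gorenstein, and $k$ times its relative canonical bundle differs from $\mathcal{O}(-1)$ by a $G$-line bundle on $\Sigma$. Its fibers are klt because $Y$ is. The group $G$ acts trivially on the fiber of this line bundle at $0$, so there is an invariant section that does not vanish at $0$, and hence vanishes nowhere. On the orbit, it agrees up to a constant with the identification defined by $gZ$. Now (a) is the continuity of volume integrals in klt families, proved in the appendix of \cite{LWX1}.

Similarly, $E(\psi_y)$ is a multiple of the logarithm of the norm of an invariant section of the Deligne pairing of $\mathcal{O}(1)$. The metric on this line bundle is continuous \cite{SZ}, and $G$ acts trivially on its fiber at $0$ because the Futaki invariant vanishes. This gives (b).

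If $w\in C^\infty(\PP^N)$ is $\omega_{\FS}$-psh, then $D(\psi_y+w)\to D_Y(\psi_Y+w)$ as $u\to0$. By \cite{CGZ}, every $\omega_{\FS}$-psh function on $Y$ is a decreasing limit of such $w$. Hence $D_Y\geq0$. In (c), we have $L(\chi_i)\to L_Y(\psi_Y+v)$ by (a), while concavity of $E$ gives
$$E(\chi_i)\leq E(\psi_{y_i}+w)+\int(v_i-w)\MA(\psi_{y_i}+w).$$
We obtain (c) by letting $i\to\infty$ and then $w\downarrow v$.

Finally, fix a rational contracting ray and $\chi\in\cH$. There is a weak geodesic ray starting at $\chi$ that stays at bounded uniform distance from it \cite{PS, BBJ}. Along this geodesic $D$ is bounded and convex \cite{Be1}, hence nonincreasing. So $\min D_Y\leq D(\chi)$ by (c), and (d) follows.
\end{proof}

\subsection*{The volume integral}
Our model for the Ding functional is
$$f(y)=L(\psi_y)=-\log\int_{X_u}e^{-\psi_y}.$$
Its Hessian on $M$ is the restriction to $\p$ of the Hermitian form
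\begin{equation}\label{Q}
Q(\eta)=\int|\eta|_{\FS}^2\,dm_\psi-\int|\tilde h_\eta|^2dm_\psi\geq\int|\eta^\perp|^2_{\FS}\,dm_\psi,\qquad\eta\in\g,
\end{equation}
where $\tilde h_\eta=h_\eta-\int h_\eta dm_\psi$. The inequality is Futaki's weighted Poincar\'e inequality \cite{Fu}.

\begin{lemma}\label{harnack}
The function $f$ is convex and positive, and
$$f\geq c\min(1,|u|^2),\qquad|\nabla f|\leq Cf,\qquad Q(\eta)\leq Cf|\eta|^2.$$
\end{lemma}
\begin{proof}
Convexity follows from \eqref{Q}. Along a contracting ray starting at $y$ we have $f\to0$, so $f$ is nonincreasing and $f(y)=\int_0^\infty sQ(\xi)ds$. For small $u$ and $s\leq1$, \eqref{normal} gives $Q(\xi)\geq c|\xi\cdot u|^2\geq c|u|^2$. This proves the first inequality, and $u\neq0$ because $X\not\cong Y$.

Let $w$ be a smooth $K$-invariant function on $\PP^N$. For small $\delta>0$, the measures $(1\pm\delta w)e^{-\psi}$ again come from $K$-invariant positively curved metrics on $\PP^N$. The same convexity argument shows that their mass on $X_u$ is at most their mass on $Y$. Hence
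\begin{equation}\label{test}
\Big|\int_{X_u}we^{-\psi}-\int_Ywe^{-\psi_Y}\Big|\leq\delta^{-1}f(y).
\end{equation}
Since $\nabla f$ and $Q$ are bounded, we may assume $f(y)\leq1$. First let $w$ be the average of $(|Z|/|gZ|)^{2/k}$ over $Kg$ in the unit ball of $M$ about the base point. Its integral on $Y$ is $1$, so \eqref{test} shows that the average of $f$ on $B(y,1)$ is at most $Cf(y)$. As $f$ is convex and positive, we get $f\leq Cf(y)$ on $B(y,\frac12)$, and then $|\nabla f|\leq Cf$. Next let $w=\sum_l(|\xi_l|^2_{\FS}-h_{\xi_l}^2)$, for an orthonormal basis $\xi_l$ of $\p$. Its integral on $Y$ is zero because $L_Y$ is $G$-invariant. Therefore $\sum_lQ(\xi_l)=\int w\,dm_\psi+|\nabla f|^2\leq Cf$.
\end{proof}

A function is called {\em constructible} if it is a polynomial in globally subanalytic functions and logarithms of positive ones. Parameter integrals of semialgebraic functions are constructible \cite{CLR, CM}, so $1-e^{-f}$ is a constructible function of $g\in G$. A positive constructible function of one variable $z$ is asymptotic to $cz^a|\log z|^m$ as $z\to0$, with $a\in\mathbb{Q}$ and $m\in\mathbb{Z}_{\geq0}$. Thus along a rational contracting ray $\gamma$ we have
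\begin{equation}\label{decay}
f(\gamma(s))\asymp s^me^{-as},\qquad a\in\mathbb{Q}_{>0}.
\end{equation}

\section{Estimates for the Ding functional}\label{secding}
In this section we compare $f$ with the Ding functional.

\begin{thm}\label{comp}
{\rm(a)} For each $\Lambda$ there is $c>0$ such that $D(\chi)\geq cf(y)$ whenever $\chi\in\cH$, $|\chi-\psi_y|\leq\Lambda$ and $|u|\leq c$.

{\rm(b)} If $\gamma$ is a rational contracting ray, then for large $s$ there are $\chi_s\in\cH$ with $|\chi_s-\psi_{\gamma(s)}|\leq C$ and $D(\chi_s)\leq Cf(\gamma(s))$.
\end{thm}

In particular, the exponent $a$ in \eqref{decay} is the decay rate of the test configuration defined by $\gamma$.

For $y\in M$, $0<\ve<\frac12$ and $r=1-\ve$, consider Aubin's equation
\begin{equation}\label{aubin}
\MA(\phi)=e^{-r\phi-\ve\psi_y}.
\end{equation}
Since $D$ is bounded below, it has a unique solution. This solution depends smoothly on $y$ and minimizes $-rE(\chi)-\log\int e^{-r\chi-\ve\psi_y}$ \cite{BM, Li, BBEGZ}. We write
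$$F_\ve(y)=-rE(\phi),\qquad\omega=\ddbar\phi,\qquad\mu=\MA(\phi),\qquad v=\phi-\psi_y,$$
so that $F_\ve(y)$ is the minimum value and $\Ric(\omega)=r\omega+\ve\omega_{\FS}$. For a probability measure $\nu$ put $\Ent_y(\nu)=\int\log(\nu/e^{-\psi_y})d\nu\geq f(y)>0$. Jensen's inequality, applied once on each side, gives for every bounded psh metric $\chi$
\begin{equation}\label{jensen}
rD(\phi)+\ve\,\Ent_y(\mu)\leq F_\ve(y)\leq rD(\chi)+\ve\,\Ent_y(m_\chi).
\end{equation}

Let $H_0$ be the least entropy of a KE probability measure on $Y$ relative to $e^{-\psi_Y}$. It is attained, because the function $Kg\mapsto\int_Y(g^*\psi_Y-\psi_Y)d\mu_{\mathrm{KE}}$ is convex and its slope at infinity in each direction $\xi$ is $\max_Yh_\xi>0$. Take $\chi=\psi_y+w$ in \eqref{jensen}, with $w$ decreasing to the potential of this KE metric as in the proof of Lemma \ref{cont}. We find that for each fixed $\ve$
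\begin{equation}\label{usc}
\limsup_{u\to0}F_\ve(y)\leq H_0\ve.
\end{equation}

\begin{lemma}\label{compact}
Let $\ve_i\to0$ and $u_i\to0$, and suppose that $F_{\ve_i}(y_i)\leq\Lambda\ve_i$. Then
$$|v|+|\nabla v|_\omega+\tr_\omega\omega_{\FS}\leq C,$$
and a subsequence of the solutions converges smoothly over $Y_\reg$ to a KE metric on $Y$. In particular $\liminf F_{\ve_i}(y_i)/\ve_i\geq H_0$.
\end{lemma}
\begin{proof}
Since $\Ric(\omega)\geq\omega/2$ and the volume is fixed, we have a uniform Sobolev inequality and a uniform lower bound for the Green function. By \eqref{jensen}, $-r\int v\,d\mu=\Ent_y(\mu)\leq\Lambda$. As $\Delta_\omega v\leq n$, we get $v\geq-C$.

The functions $v-\sup v$ cannot tend to $-\infty$ locally uniformly over $Y_\reg$. Indeed, the singular set of $Y$ has codimension at least two, so through a maximum point of $v$ we can pass a linear curve section of $X_u$ that meets a small fixed sphere away from that set, and apply the maximum principle on it. By Hartogs' lemma, $v-\sup v$ is bounded in $L^1_{\mathrm{loc}}(Y_\reg)$. If $\sup v\to\infty$, then $v\to\infty$ in measure, which together with $v\geq-C$ contradicts $\int e^{-rv}e^{-\psi}=1$. So $|v|\leq C$.

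The Chern-Lu inequality gives $\Delta_\omega(\log\tr_\omega\omega_{\FS}-Cv)\geq\tr_\omega\omega_{\FS}-C'$, and thus $\tr_\omega\omega_{\FS}\leq C$. Then $\Delta_\omega v$ is bounded, and so is $|\nabla v|_\omega$ by the Bochner formula and Moser iteration. Over compact subsets of $Y_\reg$ the metrics $\omega$ and $\omega_{\FS}$ are uniformly equivalent by \eqref{aubin}, and higher estimates follow from Evans-Krylov and Schauder. The limit is a bounded solution of the KE equation. The entropies converge by Lemma \ref{cont}(a), so the last claim follows from \eqref{jensen}.
\end{proof}

The limits in the next proposition will be vector fields that are controlled only in the Fubini-Study norm, which is much weaker than the KE norm. The following lemma deals with this.

\begin{lemma}\label{liouville}
Fix a KE metric $\omega$ on $Y$. Let $U$ be a smooth $(1,0)$ vector field on $Y_\reg$ with $\db^*\db U=0$, such that $|U|_{\FS}$ and $|\db U|_\omega$ lie in $L^2(\omega^n)$. Then $U\in\g$. Moreover there are vector fields $U_j$ with compact support in $Y_\reg$ such that $U_j\to U$ and $\db U_j\to0$ in $L^2(\omega)$.
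\end{lemma}
\begin{proof}
Unmarked norms refer to $\omega$. We have $\omega\geq c\,\omega_{\FS}$, since this holds for the limits in Lemma \ref{compact} and is preserved by $G$. Hence $|U|^2\leq C|U|^2_{\FS}\,\omega^n/\omega_{\FS}^n$. As $Y$ is klt, a small positive power of $|U|$ is integrable, so $\log(1+|U|^2)\in L^3$.

Put $a=|\nabla^{1,0}U|$ and $b=|\db U|$. The equations for $U$ and $\omega$ give $\Delta|U|^2=a^2+b^2-|U|^2$, and we have $|\de|U|^2|\leq|U|(a+b)$. For $R\geq1$ and $p=R^2+|U|^2$, we find
$$R^2\Delta\log p\geq\frac{R^4(a^2+b^2)-2R^2|U|^2ab}{p^2}-\frac{R^2|U|^2}{p}\geq\frac{R^4a^2}{2p^2}-2b^2-\frac{R^2|U|^2}{p}.$$
Multiply by $\beta_j$ and integrate. The left hand side tends to zero by \eqref{cutoff}. So $w_R=\min(|U|,R)$ satisfies
$$\int|\nabla w_R|^2\leq C+C\int w_R^2,$$
with $C$ independent of $R$. On the other hand, the H\"older and Sobolev inequalities give for every $R_0$
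$$\int w_R^2\leq CR_0^2+C\,\mathrm{Vol}\{|U|>R_0\}^{1/n}\int(|\nabla w_R|^2+w_R^2).$$
Fixing $R_0$ large and letting $R\to\infty$, we see that $|U|$ and $\nabla|U|$ are in $L^2$.

Let $\vartheta$ be a cutoff function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. If we let first $j\to\infty$ and then $R\to\infty$, the fields $\beta_j\vartheta(|U|/R)U$ converge to $U$ in $L^2$, and their $\db$ converges to $\db U$. Since $\db U$ is orthogonal to the $\db$ of any compactly supported field, $\db U=0$. By normality $U\in\g$.
\end{proof}

\begin{prop}\label{hess}
The function $F_\ve$ is convex. For each $\Lambda$ there are $c,C>0$ such that, if $\ve\leq c$, $|u|\leq c$ and $F_\ve(y)\leq\Lambda\ve$, then
$$\Hess F_\ve(\xi,\xi)\leq Cf(y)|\xi|^2.$$
If in addition $f(y)\leq\ve$, then $\Hess F_\ve\geq c\,\Hess f$ at $y$.
\end{prop}
\begin{proof}
All $L^2$ products are taken with respect to $\mu$. We measure sections of $T\PP^N|_{X_u}$ with $\omega_{\FS}$, and $TX$-valued $(0,1)$-forms with $\omega$.

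{\em Step 1: the Hessian.} This is a Bochner computation as in \cite{BM, Be1}. The first positive eigenvalue of $-\Delta_\omega$ exceeds $r$, so for $\xi\in\g$ we can solve $\Delta_\omega\theta+r\theta+\ve h_\xi=0$. Put
$$V=\nabla^{1,0}_\omega\theta,\qquad A=\db V,\qquad W=\xi-V.$$
The tensor $A$ is symmetric with respect to $\omega$, and commuting derivatives gives
\begin{equation}\label{divA}
\nabla_iA^i_{\bar\jmath}=\de_{\bar\jmath}\Delta_\omega\theta+R_{i\bar\jmath}V^i=-\ve\langle W,\de_j\rangle_{\FS}.
\end{equation}
Hence for every $(1,0)$ vector field $V'$ on $X$ we have
\begin{equation}\label{EL}
\langle A,\db V'\rangle=\ve\langle W,V'\rangle.
\end{equation}
It follows that
$$q(\xi,\xi'):=\ve\langle W_\xi,\xi'\rangle=\langle A_\xi,A_{\xi'}\rangle+\ve\langle W_\xi,W_{\xi'}\rangle$$
is a nonnegative Hermitian form on $\g$. Along a geodesic with direction $\xi\in\p$ we have $\dot\phi=\theta$, so
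$$F_\ve'=\ve\int h_\xi d\mu,\qquad F_\ve''=\ve\int(|\xi|^2_{\FS}+h_\xi\Delta_\omega\theta)d\mu=q(\xi,\xi).$$
In particular $F_\ve$ is convex.

Let $\zeta\in\g$ be the orthogonal projection of $W$ to $\g$, and put
$$\eta=\xi-\zeta,\qquad W'=W-\zeta=\eta-V.$$
It suffices to prove the estimates along a sequence as in Lemma \ref{compact}, with arbitrary $\xi=\xi_i$. We pass to subsequences freely and drop the index. The measures $\mu$ and $m_\psi$ are uniformly equivalent, and the $L^2$ norm on $\g$ is uniformly equivalent to a fixed norm.

{\em Step 2: $\|W'\|\leq C\|A\|$.} We have $\db W'=-A$ and $\omega_{\FS}\leq C\omega$. The Bochner-Kodaira formula for $T\PP^N|_{X_u}$ therefore gives $\|\nabla W'\|\leq C\|A\|+C\|W'\|$. By the Sobolev inequality and Rellich's theorem, $W'$ subconverges strongly in $L^2$ whenever the right hand side is bounded.

If the claim fails, we may assume that $\|W'\|=1$ and $\|A\|\to0$. The limit $W'_\infty$ is a holomorphic section of $T\PP^N$ over $Y_\reg$, of norm one and orthogonal to $\g$. Since $Y$ is normal, is embedded by a complete linear system, and has $H^1(Y,\mathcal{O})=0$, this section comes from $\mathfrak{gl}(N+1)$. Now $dP_u(\eta)=dP_u(W')$, so \eqref{normal} shows that $\eta\cdot u$ converges to a vector whose image under $dj_0$ is the element of $\mathbb{T}$ defined by $W'_\infty$. By the definition of a slice this vector is zero. So $W'_\infty$ is tangent to $Y$ and lies in $\g$, a contradiction.

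{\em Step 3: $\ve\|W\|\leq o(1)\|A\|$.} Normalize $\|W\|=1$. Since $\ve\to0$, we may assume that $\|A\|\to0$. By Step 2, $W$ converges to an element of $\g$ of norm one. Given $\delta>0$, Lemma \ref{liouville} approximates it in $L^2$ by a field $V'$ with compact support in $Y_\reg$ and $\|\db V'\|<\delta$. Transplanting $V'$ to $X_u$ and using \eqref{EL}, we get $\ve\leq2\delta\|A\|$ far enough along the sequence.

{\em Step 4: $c\|A\|^2\leq Q(\eta)\leq C\|A\|^2$.} Let $\dv V=\de_iV^i-\psi_iV^i$ be the divergence with respect to $m_\psi$. Integration by parts gives
\begin{align*}
\int|\dv V|^2dm_\psi&=\int\Big(|V|_{\FS}^2+A^i_{\bar\jmath}\overline{A^j_{\bar\imath}}\Big)dm_\psi,\\
\int\langle\eta,V\rangle_{\FS}\,dm_\psi&=-\int\tilde h_\eta\overline{\dv V}dm_\psi.
\end{align*}
The contraction in the first line involves no metric, and it equals $|A|^2_\omega$ because $A$ is symmetric with respect to $\omega$. Setting $w=\dv V+\tilde h_\eta$, we obtain
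\begin{equation}\label{key}
Q(\eta)+\int|w|^2dm_\psi=\int\left(|W'|^2_{\FS}+|A|_\omega^2\right)dm_\psi.
\end{equation}
Together with Step 2 this proves the upper bound.

For the lower bound, suppose that $\|A\|=1$ and $Q(\eta)\to0$. Then $W'$ converges strongly and $A$ converges weakly. The limit $W'_\infty$ is tangent to $Y$ by \eqref{Q}, and $\db W'_\infty=-A_\infty\in L^2$. By \eqref{EL} and Step 3, $\db^*A_\infty=0$. So $W'_\infty$ is smooth, and Lemma \ref{liouville} gives $W'_\infty\in\g$. Being orthogonal to $\g$, it vanishes, and so does $A_\infty$. Since $\mu=e^{-rv}e^{-\psi}$, we have
$$\de_{\bar\jmath}w=\langle W',\de_j\rangle_{\FS}+\nabla_iA^i_{\bar\jmath}+rv_iA^i_{\bar\jmath}.$$
By \eqref{divA} and Lemma \ref{compact}, the right hand side is bounded in $L^2(\omega)$ and tends to zero weakly over $Y_\reg$. Thus $w$ converges strongly in $L^2$ to a holomorphic function on $Y_\reg$ with mean zero, that is, to zero. This contradicts \eqref{key}.

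{\em Step 5: conclusion.} If $f\leq\ve$, then Step 4 and Lemma \ref{harnack} give
$$Q(\xi)\leq2Q(\eta)+2Q(\zeta)\leq C\|A\|^2+C\ve\|W\|^2=Cq(\xi,\xi),$$
which is the lower bound. For the upper bound, let $\ve\kappa$ be the largest eigenvalue of $q$ with respect to the $L^2$ norm, and let $\xi$ be a unit eigenvector. Then $\zeta=\kappa\xi$ and $\eta=(1-\kappa)\xi$, so
$$\ve\kappa(1-\kappa)=\|A\|^2+\ve\|W'\|^2\leq CQ(\eta)\leq C(1-\kappa)^2f.$$
In particular $\kappa\leq1$. If $\kappa=1$ then $A=0$, so $W=0$ by Step 3, which is impossible as $\zeta=\xi$. Hence $\ve\kappa\leq Cf$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comp}]
Along any contracting ray, $F_\ve$ is convex, nonnegative, and bounded above by \eqref{usc}. So it is nonincreasing and its derivative tends to zero.

We first prove (b). Fix a large $s$, and put $\Lambda=H_0+1$ and $\ve=C_1f(\gamma(s))$, with $C_1$ to be chosen. The set of $\sigma\geq s$ where $F_\ve(\gamma(\sigma))\leq\Lambda\ve$ is an interval $[s_0,\infty)$. Proposition \ref{hess} applies on this interval, so \eqref{usc} and \eqref{decay} give
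$$F_\ve(\gamma(s_0))\leq H_0\ve+C\int_{s_0}^\infty(\sigma-s_0)f(\gamma(\sigma))d\sigma\leq H_0\ve+C_2f(\gamma(s)),$$
where $C_2$ does not depend on $C_1$. If $C_1>C_2$, this is less than $\Lambda\ve$, and therefore $s_0=s$. Let $\chi_s$ be the solution of \eqref{aubin} at $\gamma(s)$. The two required bounds follow from Lemma \ref{compact} and \eqref{jensen}.

Suppose now that (a) fails. Then there are $y_i=Kg_i$ and $\chi_i$ with $u_i\to0$, $|\chi_i-\psi_{y_i}|\leq\Lambda$ and $D(\chi_i)=o(f(y_i))$. By Lemma \ref{cont}, the $\chi_i$ subconverge to a minimizer of $D_Y$, which is a KE metric. Replacing $g_i$ by $gg_i$ for a fixed $g\in G$, we can arrange that $\Ent_{y_i}(m_{\chi_i})\to H_0$. By Lemma \ref{harnack} this changes $f(y_i)$ by a bounded factor. With $\ve_i=f(y_i)$, \eqref{jensen} gives
$$F_{\ve_i}(y_i)\leq(H_0+o(1))\ve_i.$$
Along a contracting ray starting at $y_i$, the functions $|u|$, $f$ and $F_{\ve_i}$ are nonincreasing. So Proposition \ref{hess} applies on the whole ray, and $F_{\ve_i}-cf$ is convex there. It is bounded, hence nonincreasing. At a point $y_i'$ far enough along the ray we get $F_{\ve_i}(y_i')\leq(H_0-c/2)\ve_i$, which contradicts Lemma \ref{compact}.
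\end{proof}

\section{Proof of the main theorem}\label{secmain}
We first look for the ray along which $f$ decays fastest. Constructible functions are definable in the o-minimal structure $\R_{\mathrm{an,exp}}$. We will use that a definable function of one variable is eventually $C^1$ and monotone, and that definable choices can be made \cite{vdDM}.

\begin{lemma}\label{trop}
Let $\Psi:\R^l\to(0,\infty)$ be a constructible function of $x=(e^{b_1},\dots,e^{b_l})$, and suppose that $\log\Psi$ is Lipschitz in $b$. Then $\log\Psi(b)=\ell(b)+O(\log(2+|b|))$, where $\ell$ is continuous, and is linear with rational coefficients on each of finitely many rational polyhedral cones covering $\R^l$.
\end{lemma}
\begin{proof}
An $l$-dimensional rational simplicial cone has the form $\{z_1\leq1,\dots,z_l\leq1\}$, where the $z_i$ are monomials in $x$ with rational exponents. We may replace the $z_i$ by their roots. Call a function {\em monomial} on the cone if, on some set $\{\max_iz_i<\delta\}$, it is either zero or a Laurent monomial in $z$ times a unit of $\R\{z\}$. This property passes to subcones.

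We claim that, given finitely many globally subanalytic functions of $x$, we can cover $\R^l$ by finitely many cones on which they are all monomial. Write $x=(x',x_l)$. By the preparation theorem \cite{LR}, there is a finite decomposition into subanalytic cylinders, on each of which our functions have the form $a(x')|x_l-\theta(x')|^pU$ with $p\in\mathbb{Q}$. Here $U$ is a function of finitely many bounded quantities of the form $a'(x')|x_l-\theta(x')|^{p'}$, and it is analytic and nonzero near the closure of their range. Apply the claim inductively to all the $a,a',\theta$, to the walls of the cylinders, and to the indicator functions of their bases. Then subdivide so that on each cone $x_l$ lies on one side of each of the resulting monomials. For small $\delta$ the set $\{\max_iz_i<\delta\}$ lies in a single cylinder, and $x_l-\theta$ is monomial. The arguments of $U$ are monomial and bounded, hence analytic in $z$. This proves the claim.

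On each cone we now have a convergent expansion $\Psi=\sum_\alpha z^\alpha P_\alpha(\log z)$, with exponents bounded below and polynomials $P_\alpha$ of bounded degree. There are finitely many minimal exponents, so after one more subdivision
$$\Psi=z^{\alpha_0}\Big(P(\log z)+O\big(|\log z|^C\max_iz_i\big)\Big),\qquad P\neq0.$$
There is $c>0$ such that every unit ball in $\R^l$ contains a point where $|P|\geq c$. Every point $b$ of the cone is within distance $O(\log(2+|b|))$ of a unit ball on which the error term is less than $c/2$. Since $\log\Psi$ is Lipschitz, the lemma follows with $\ell=\log z^{\alpha_0}$.
\end{proof}

\begin{prop}\label{kempf}
There is a rational contracting ray $\gamma$, with direction $\lambda$, such that $f(\gamma(s))\asymp s^me^{-s}$ and, for large $s$,
\begin{equation}\label{far}
f(y)\leq e^{-s}\quad\Longrightarrow\quad d_M(\gamma(0),y)\geq|\lambda|s-C\log s.
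\end{equation}
\end{prop}
\begin{proof}
Let $o\in M$ be the base point. Let $p(s)$ be the point of the convex set $\{f\leq e^{-s}\}$ closest to $o$, and put $R(s)=d_M(o,p(s))$. These are definable functions of $s$. By \eqref{decay} we have $R(s)\leq Cs$, so $R'$ is eventually bounded. Nonpositive curvature gives $d_M(p(s),p(s'))^2\leq R(s')^2-R(s)^2$ for $s'>s$, and hence
\begin{equation}\label{step}
d_M(p(s),p(s+1/s))\leq C.
\end{equation}

We claim that $p(s)$ stays within distance $O(\log s)$ of a fixed flat. Choose a definable Cartan decomposition $p(s)=Ka(s)\kappa(s)$, where $\kappa(s)\in K$ and $a(s)=e^{b(s)/2}$, with $b(s)$ in a closed Weyl chamber of a maximal abelian subspace $\mathfrak{a}\subset\p$. Then $\kappa(s)$ has a limit $\kappa_\infty$, and $\alpha(b(s))/\log s$ has a limit in $[-\infty,\infty]$ for each root $\alpha$. The roots with limit $+\infty$ define a unipotent subgroup $U$, and the others define an opposite parabolic subgroup $P$. Write $\kappa(s)\kappa_\infty^{-1}=\pi(s)\nu(s)$, with $\pi(s)\in P$ and $\nu(s)\in U$ tending to the identity. Factoring $\pi$ into a torus element and elements of root groups, we see that $a\pi a^{-1}$ and its inverse have norm at most $s^C$. So
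$$d_M(p(s),Ka(s)\nu(s)\kappa_\infty)=O(\log s).$$

Put $s_0=s$ and $s_{i+1}=s_i+1/s_i$, and write $\nu(s_{i+1})\nu(s_i)^{-1}=\exp N_i$. By \eqref{step}, $b(s_{i+1})-b(s_i)$ is bounded and $|\Ad(a(s_i))N_i|\leq s_i^C$. For each root of $U$, l'H\^opital's rule gives $s\,\alpha(b'(s))\to\infty$. Therefore, for any fixed $C'$ and all large $s$,
$$|\Ad(a(s))N_i|\leq s_i^C(s/s_i)^{C'}.$$
If $C'$ is large, the sum over $i$ is bounded by a power of $s$. Now $\nu(s)^{-1}=\lim_i\exp N_i\cdots\exp N_0$, and in a unipotent group such a product is bounded by a polynomial in the sum of the norms of the exponents. So $a\nu^{\pm1}a^{-1}$ is bounded by a power of $s$, and
$$d_M(p(s),Ke^{b(s)/2}\kappa_\infty)=O(\log s),$$
as claimed.

By Lemma \ref{harnack}, $\log(1-e^{-f})$ is Lipschitz on $M$. We apply Lemma \ref{trop} to $1-e^{-f}$ on the flat $b\mapsto Ke^{b/2}\kappa_\infty$, in rational coordinates on $\mathfrak{a}$, and obtain $\ell(b(s))\leq-s+C\log s$. Let $\lambda$ be a point of least norm in $\{\ell\leq-1\}$. This set is a finite union of rational polyhedra and the quadratic form is rational, so $\lambda$ is rational. We have $R(s)=|b(s)|\geq|\lambda|(s-C\log s)$, which is \eqref{far} for $\gamma(s)=Ke^{s\lambda/2}\kappa_\infty$. Since $\ell(\lambda)=-1$, this ray is contracting by Lemma \ref{harnack}, and \eqref{decay} holds with $a=1$.
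\end{proof}

Let $d$ be the Mabuchi distance on $\cH$, defined by the norms of $L^2(\MA(\phi))$. We recall that any two points of $\cH$ are joined by a weak geodesic whose length is their distance, and that $d$ satisfies the usual first variation formula \cite{Ch}. The distribution of the velocity of a geodesic with respect to its Monge-Amp\`ere measure is constant in time \cite{Be2}. We have $d(\phi,\chi)\leq\sup|\phi-\chi|$, and the completion of $(\cH,d)$ is a CAT(0) space \cite{Da}.

\begin{lemma}\label{dist}
There is $\alpha>0$ such that, if $|u|$ and $|u'|$ are small, then
$$|d(\psi_y,\psi_{y'})-d_M(y,y')|\leq C(|u|+|u'|)^\alpha d_M(y,y').$$
\end{lemma}
\begin{proof}
Join $y$ to $y'$ in unit time by a geodesic with direction $\xi$. The corresponding path in $\cH$ is a subgeodesic, so it lies below the weak geodesic with the same endpoints. The velocity of the latter is therefore at least $h_\xi$ at the initial time and at most $h_\xi$ at the final time. Since its distribution is constant,
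$$\int_{X_u}(h_\xi)_+^2+\int_{X_{u'}}(h_\xi)_-^2\leq d(\psi_y,\psi_{y'})^2\leq\int_{X_u}(h_\xi)_-^2+\int_{X_{u'}}(h_\xi)_+^2,$$
where we use the normalized Fubini-Study volumes. The $\delta$-neighborhood of the singular set in $Y$ has volume $O(\delta^2)$. By the \L ojasiewicz inequality and the implicit function theorem, $X_u$ contains a graph over the rest of $Y$ with $C^1$ norm $O(|u|\delta^{-C})$, when $\delta$ is a small power of $|u|$. As the total volumes agree, both sides above equal $|\xi|^2(1+O((|u|+|u'|)^\alpha))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a solution of \eqref{flow2}, the slice given by Lemma \ref{slice}, and the ray $\gamma$ given by Proposition \ref{kempf}. The ray defines a test configuration $\cX$ with central fiber $Y$, and $a(\cX)=1$ by Theorem \ref{comp}. To simplify the formulas we divide all distances by $|\lambda|=\|\cX\|$, so that $\gamma$ has unit speed.

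{\em Step 1: contraction.} As in \cite{Lam}, we use that \eqref{flow2} differs from the gradient flow of $D$ by an integrable error. Since $\rho$ is bounded,
\begin{equation}\label{dD}
\frac{d}{dt}D(\phi_t)=-\int\rho(1-e^{-\rho})\MA(\phi_t)\leq-c\|\rho\|_{L^2}^2.
\end{equation}
Moser iteration for $\dot\rho=\Delta\rho+\rho-\int\rho\,dm_{\phi_t}$ gives $\sup|\rho_t|^2\leq C\int_{t-1}^t\|\rho\|^2_{L^2}$, so $\sup|\rho_t|^2$ is integrable in $t$. Since $\int(e^\rho-1)dm_{\phi_t}=0$, we have $\frac{d}{dt}L(\phi_t)=\int\rho\,dm_{\phi_t}=O(\sup|\rho_t|^2)$. So $L(\phi_t)$ is bounded. As $L(\psi_{y_t})\to0$, Lemma \ref{slice} improves to
\begin{equation}\label{bounded}
|\phi_t-\psi_{y_t}|\leq C.
\end{equation}

The gradient of $D$ is $e^{-\rho}-1$, and $D$ is convex along weak geodesics \cite{Be1}. Hence for every $\chi\in\cH$,
$$\frac{|\lambda|^2}{2}\frac{d}{dt}d(\phi_t,\chi)^2\leq D(\chi)-D(\phi_t)+C\sup|\rho_t|^2d(\phi_t,\chi).$$
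If $D(\chi)\leq Ce^{-s}$, then integrating this inequality gives
\begin{equation}\label{contract}
d(\phi_t,\chi)\leq d(\phi_{t'},\chi)+C\qquad\text{for }t'\leq t\leq e^s,
\end{equation}
and $\int_0^{e^s}D(\phi_t)dt\leq C(1+d(\phi_0,\chi)^2)$. By Theorem \ref{comp}(b) we can take $\chi=\chi_{s+m\log s}$, which is within $O(\log s)$ of $\psi_{\gamma(s)}$. This shows that $\int_0^{e^s}D(\phi_t)dt\leq Cs^2$. Using \eqref{dD} we deduce that $D(\phi_{e^s})\leq Cs^2e^{-s}$, and that
\begin{equation}\label{length}
\int_1^{e^s}\|\rho\|_{L^2}dt\leq s^{1/2}\Big(\int_1^{e^s}t\|\rho\|^2_{L^2}dt\Big)^{1/2}\leq Cs^{3/2}.
\end{equation}
Put $x(s)=y_{e^s}$. By \eqref{bounded} and Theorem \ref{comp}(a),
\begin{equation}\label{level}
f(x(s))\leq Cs^2e^{-s}.
\end{equation}

{\em Step 2: the flow follows $\gamma$.} Fix a large $T$. Let $J=\lfloor T^{3/4}\rfloor$, $\delta=T/J$ and $\tau=C_0\log T$, where $C_0$ is a large constant. For $1\leq i\leq J$ put
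$$x_i=x(i\delta),\qquad\gamma_i=\gamma(i\delta),\qquad r_i=d_M(x_i,\gamma_i).$$
At all these points $|u|\leq e^{-c\delta}$, by \eqref{level} and Lemma \ref{harnack}. The Mabuchi distances between the corresponding metrics are $O(T)$ by \eqref{contract}. So by Lemma \ref{dist} they agree with the distances in $M$ up to $O(1)$. From \eqref{contract} and \eqref{length} we get
\begin{equation}\label{forward}
r_1\leq C\delta,\qquad d_M(x_{i-1},\gamma_i)\geq r_i-\tau,\qquad\sum_id_M(x_{i-1},x_i)\leq CT^{3/2}.
\end{equation}

We claim that also
\begin{equation}\label{backward}
d_M(x_i,\gamma_{i-1})^2\geq r_i^2-3r_i\sqrt{\delta\tau}.
\end{equation}
We may assume that $r_i\geq\sqrt{\delta\tau}$. Let $z(l)$, $0\leq l\leq r_i$, be the unit speed geodesic from $\gamma_i$ to $x_i$. By convexity $f\leq T^Ce^{-i\delta}$ along it. Hence \eqref{far} gives $d_M(\gamma(0),z(l))\geq i\delta-\tau$, and so $d_M(\gamma_{i-1},z(l))\geq\delta-\tau$. The function $d_M(\gamma_{i-1},z(l))^2-l^2-\delta^2$ is convex, vanishes at $l=0$, and is at least $-3\delta\tau$ at $l=\sqrt{\delta\tau}$. It is therefore at least $-3r_i\sqrt{\delta\tau}$ at $l=r_i$, which proves \eqref{backward}.

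The quadrilateral inequality in a Hadamard manifold reads
$$d_M(x_{i-1},\gamma_i)^2+d_M(x_i,\gamma_{i-1})^2\leq r_{i-1}^2+r_i^2+2\delta\,d_M(x_{i-1},x_i).$$
Combining it with \eqref{forward} and \eqref{backward}, we obtain
$$r_i^2\leq r_{i-1}^2+2\delta\,d_M(x_{i-1},x_i)+5r_i\sqrt{\delta\tau}.$$
Summing over $i$, we see that $R=\max_ir_i$ satisfies
$$R^2\leq CT^{7/4}+CRT^{7/8}\sqrt{\log T}.$$
Hence $d_M(x(T),\gamma(T))\leq CT^{9/10}$. The map $y\mapsto\psi_y$ is Lipschitz for the uniform norm, so this and \eqref{bounded} give \eqref{asym} for $\cX$ at $t=e^T$.

{\em Step 3: uniqueness.} Let $\cX'$ be any test configuration with $a(\cX')\geq1$. Let $\Gamma,\Gamma'$ be the weak geodesic rays from $\phi_0$ associated with $\cX,\cX'$. They stay at bounded uniform distance from the rays \eqref{ray}, and their speeds are $1$ and $\|\cX'\|/\|\cX\|$ \cite{PS, Hi}. Fix $a<1$. For large $T$ there is $\chi\in\cH$ at bounded distance from $\Gamma'_{T/a}$ with $D(\chi)\leq Ce^{-T}$. By \eqref{contract} and Step 2, for each fixed $\vartheta\in(0,1)$ we have
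$$d(\Gamma_T,\chi)\leq d(\Gamma_{\vartheta T},\chi)+o(T).$$
Since $s\mapsto d(\Gamma_s,\chi)^2-(T-s)^2$ is convex, it follows that
$$d(\Gamma_0,\chi)^2\geq\vartheta T^2+d(\Gamma_T,\chi)^2-o(T^2).$$
Divide by $T^2$, let $T\to\infty$, and then let $\vartheta,a\to1$. We get
$$\frac{\|\cX'\|^2}{\|\cX\|^2}\geq1+\lim_{T\to\infty}\frac{d(\Gamma_T,\Gamma'_T)^2}{T^2}.$$
So $\cX$ has least norm. If equality of norms holds, then the convex function $d(\Gamma_T,\Gamma'_T)$ vanishes identically. A geodesic ray determines its normal ample test configuration \cite{BBJ}, so $\cX'=\cX$. In particular $\cX$ depends neither on the slice nor on the initial metric.
\end{proof}

It remains to justify \eqref{period} for all test configurations with central fiber $Y$. By Theorem \ref{comp} it is enough to know that, for any slice, each of them is given by a rational contracting ray. This follows from the local structure of the stack of K-semistable Fano varieties \cite{AHR, Xu}. The fiber over $[Y]$ of the map to its good moduli space is $[\Sigma'/\Aut(Y)]$, where $\Sigma'$ is affine and its only closed orbit is a fixed point. Our family is induced by an equivariant map $\Sigma\to\Sigma'$. This map is unramified at $0$ by the condition on $dj_0$, and is therefore a closed immersion. A test configuration with central fiber $Y$ comes from a one-parameter subgroup of $G$ that contracts the image of $u_0$ in $\Sigma'$, and hence contracts $u_0$.

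\section{Proof of Theorem \ref{example}}\label{secex}
We first recall the balanced filtration \cite{IN}. In a slice, it is the rational ray of least norm among those along which $|u|^2=O(e^{-s})$. By what we have just proved, the test configuration of Theorem \ref{main} is the rational ray of least norm among those along which $f\leq e^{-s+o(s)}$. If $Y$ is smooth, the volume is a smooth function on a versal deformation, and its linear term is invariant and so vanishes on $\Sigma$. Then $f\asymp|u|^2$ by Lemma \ref{harnack}, and the two agree.

\subsection*{The limit}
Put $\Phi(x)=x_1^6+\dots+x_6^6+x_7^3+x_8^2$, where $x_7,x_8$ have weights $2,3$. Let $\cN$ be the space of pairs $u=(A,B)$ of binary forms of degrees $3$ and $6$ in $t=(t_0,t_1)$. Let $X_u$ be the blowup of
$$\{\Phi(x)+A(t)x_1^3+B(t)=0\}\subset\PP(1^8,2,3)$$
along the smooth sixfold $\Pi=\{t=0,\Phi=0\}$. If $H$ is the hyperplane class and $E_\Pi$ is the exceptional divisor, then $-K_{X_u}=7H-E_\Pi$ is ample. Our manifold $X$ corresponds to $u_0=(t_0^3,t_0^6+t_1^6)$. The variety $Y=X_0$ is klt, and is singular along the line $\{x=0\}$.

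The Fano manifold $\Pi$ has index $5$. It has a metric $\omega_\Pi$ with $\Ric(\omega_\Pi)=5\omega_\Pi$, since the exponents $a_i$ of $\Phi$ satisfy the criterion $1<\sum_i1/a_i<1+7/\max_ia_i$ of \cite{LST}. Write $\omega_\Pi=\ddbar\log\|x\|^2$, where $\|x\|$ is homogeneous of weighted degree one. Following Calabi's ansatz, we look for a metric on $-K_Y$ of the form
$$6\log\|x\|^2+\log|t|^2+\chi(\varrho),\qquad\varrho=\log(|t|^2/\|x\|^2).$$
Put $p=\chi'\in(0,6)$ and $\Theta(p)=\chi''$. The KE equation is $(6-p)^6(1+p)\chi''=Ce^{\varrho-\chi}$, or equivalently
$$\frac{d}{dp}\big((6-p)^6(1+p)\Theta\big)=(1-p)(6-p)^6(1+p).$$
It is solved by
$$\Theta(p)=\frac{p(6-p)(3+2p)}{18(1+p)}.$$
Since $\Theta$ is positive on $(0,6)$ with simple zeros at the endpoints, $\chi=\max(0,6\varrho)+O(1)$. So we get a bounded KE metric on $Y$. As $X$ degenerates to $Y$, it is K-semistable \cite{Li}. Its K-polystable degeneration is $Y\not\cong X$, so it has no KE metric.

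\subsection*{The slice}
A vector field on $Y$ lifts to a degree zero derivation of $\C[x,t]/(\Phi)$ that preserves the ideal $(t_0,t_1)$. The derivations of $\C[x]/(\Phi)$ are generated by the Euler field and by the fields $\Phi_i\de_j-\Phi_j\de_i$, which have positive degree. Hence $G=GL(2)$, acting on $t$.

We identify $H^0(X_u,-kK_{X_u})$ with the span of the monomials of degree $7k$ that have degree at least $k$ in $t$ and at most one in $x_8$. This gives an equivariant map $j:\cN\to\mathbb{H}$. If $dj_0(A,B)\in\mathbb{T}$, then the first order deformation is trivial, so along the singular line $Ax_1^3+B$ lies in the Jacobian ideal of $\Phi$. This forces $A=B=0$. So we have a slice.

Both of our test configurations are canonical, so they are preserved by the automorphisms of $X$ that multiply $t_0$ and $t_1$ by cube roots of unity. The flags that they define in $\C^2$ are then coordinate flags, or trivial. So both are given by diagonal rays, along which
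$$u=(z_0^3t_0^3,\ z_0^6t_0^6+z_1^6t_1^6),\qquad|z_i|^2=e^{-\lambda_is},\quad\lambda_i>0.$$
A monomial of degree $(kd_0,kd_1)$ in $(t_0,t_1)$ has weight $k\lambda_0(d_0-1)+k\lambda_1(d_1-1)$. As $k\to\infty$, the variable $p=d_0+d_1-1$ has density proportional to $(6-p)^6(1+p)$ on $[0,6]$, with mean $1$ and variance $\frac35$. Given $p$, the variable $d_0-d_1$ is uniform on $[-1-p,1+p]$, so its variance is $\frac{23}{15}$. Therefore
\begin{equation}\label{norm}
|\lambda|^2=\frac{8\lambda_0^2-7\lambda_0\lambda_1+8\lambda_1^2}{15}.
\end{equation}

\subsection*{The volume integral}
For small $z_0,z_1$ we have $|u|^2\asymp|z_0|^6+|z_1|^{12}$. We claim that
\begin{equation}\label{fex}
f\asymp|z_0|^6+|z_1|^{10}.
\end{equation}
The part of $\int_{X_u}e^{-\psi}$ away from the singular line is smooth in $u$. Near the line, use a partition of unity and an affine coordinate $\tau$ on it. There the measure is $w(\tau,x)$ times the square modulus of the Poincar\'e residue of $d\tau\wedge dx$, with $w\geq0$ smooth and independent of $u$. Scaling $x$ by $R$ multiplies this square modulus by $R^{10}$.

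For the upper bound, let $R_0=C(|A|^{1/3}+|B|^{1/6})$. By scaling, the region of weighted radius $R_0$ about the line has mass $O(R_0^{10})$, both on $X_u$ and on $Y$. Each dyadic annulus of radius $R\geq R_0$ contributes $R^{10}\Psi_R(R^{-3}A,R^{-6}B)$, where the $\Psi_R$ are uniformly $C^2$ near zero. The total volume is invariant under $(A,B)\mapsto(\zeta^3A,\zeta^6B)$ for $|\zeta|=1$, and averaging over $\zeta$ removes the linear terms. Hence
$$f\leq CR_0^{10}+C\sum_{R}\left(R^4|A|^2+R^{-2}|B|^2\right)\leq C\left(|A|^2+|B|^{5/3}\right),$$
which is the upper bound in \eqref{fex}.

For the lower bound, Lemma \ref{harnack} gives $f\geq c|z_0|^6$. The function $f$ is convex in $\log|z_0|$, and continuous at $z_0=0$ by Lemma \ref{cont}(a). So $f(z_0,z_1)\geq f(0,z_1)$, and we may take $A=0$ and $B=z_1^6t_1^6$. For fixed $\tau$, the integral $\mathcal{J}(\beta)$ over $\{\Phi=\beta\}$ is the density of the pushforward of $w|dx|^2$ by $\Phi$. For a test function $w$ of one complex variable and $a\geq2$ we have
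$$\int_\C e^{\sqrt{-1}\,\mathrm{Re}(\zeta x^a)}w(x)|dx|^2=c_aw(0)|\zeta|^{-2/a}+O(|\zeta|^{-3/a}),\qquad c_a>0.$$
Applying this to each variable, the Fourier transform of $\mathcal{J}$ is $c\,w(\tau,0)|\zeta|^{-11/3}+O(|\zeta|^{-23/6})$. By Fourier inversion,
$$\mathcal{J}(\beta)=\text{(affine function of $\beta$)}-c'w(\tau,0)|\beta|^{5/3}+O(|\beta|^{11/6}),$$
where $c'$ is a positive multiple of $\int_\C(1-\cos\mathrm{Re}\,\zeta)|\zeta|^{-11/3}|d\zeta|^2$. Now put $\beta=-B(\tau)$ and integrate in $\tau$. The linear terms again cancel by invariance, and we find $f(0,z_1)\asymp|z_1|^{10}$. This proves \eqref{fex}.

It follows that the test configuration of Theorem \ref{main} minimizes \eqref{norm} on $\{\lambda_0\geq\frac13,\lambda_1\geq\frac15\}$, while the balanced filtration minimizes it on $\{\lambda_0\geq\frac13,\lambda_1\geq\frac16\}$. In both cases the partial derivatives of \eqref{norm} are positive at the corner, which is therefore the minimum. The largest weight occurs at $(d_0,d_1)=(7,0)$, so $b=6\lambda_0-\lambda_1$. This is $\frac95$ in the first case and $\frac{11}{6}$ in the second, and Theorem \ref{example} is proved.

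\begin{thebibliography}{99}
\bibitem{AHR} Alper, J., Hall, J., Rydh, D. {\em A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. (2) {\bf 191} (2020), 675--738.
\bibitem{Au} Aubin, T. {\em R\'eduction du cas positif de l'\'equation de Monge-Amp\`ere sur les vari\'et\'es k\"ahl\'eriennes compactes \`a la d\'emonstration d'une in\'egalit\'e}, J. Funct. Anal. {\bf 57} (1984), 143--153.
\bibitem{Bam} Bamler, R. {\em Convergence of Ricci flows with bounded scalar curvature}, Ann. of Math. (2) {\bf 188} (2018), 753--831.
\bibitem{BM} Bando, S., Mabuchi, T. {\em Uniqueness of Einstein K\"ahler metrics modulo connected group actions}, in {\em Algebraic geometry, Sendai, 1985}, 11--40, North-Holland, 1987.
\bibitem{BBEGZ} Berman, R.J., Boucksom, S., Eyssidieux, P., Guedj, V., Zeriahi, A. {\em K\"ahler-Einstein metrics and the K\"ahler-Ricci flow on log Fano varieties}, J. Reine Angew. Math. {\bf 751} (2019), 27--89.
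\bibitem{BBJ} Berman, R.J., Boucksom, S., Jonsson, M. {\em A variational approach to the Yau-Tian-Donaldson conjecture}, J. Amer. Math. Soc. {\bf 34} (2021), 605--652.
\bibitem{Be1} Berndtsson, B. {\em A Brunn-Minkowski type inequality for Fano manifolds and some uniqueness theorems in K\"ahler geometry}, Invent. Math. {\bf 200} (2015), 149--200.
\bibitem{Be2} Berndtsson, B. {\em Probability measures associated to geodesics in the space of K\"ahler metrics}, in {\em Algebraic and analytic microlocal analysis}, 395--419, Springer, 2018.
\bibitem{Ca} Cao, H.-D. {\em Deformation of K\"ahler metrics to K\"ahler-Einstein metrics on compact K\"ahler manifolds}, Invent. Math. {\bf 81} (1985), 359--372.
\bibitem{Ch} Chen, X. {\em The space of K\"ahler metrics}, J. Differential Geom. {\bf 56} (2000), 189--234.
\bibitem{CS} Chen, X., Sun, S. {\em Calabi flow, geodesic rays, and uniqueness of constant scalar curvature K\"ahler metrics}, Ann. of Math. (2) {\bf 180} (2014), 407--454.
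\bibitem{CSW} Chen, X., Sun, S., Wang, B. {\em K\"ahler-Ricci flow, K\"ahler-Einstein metric, and K-stability}, Geom. Topol. {\bf 22} (2018), 3145--3173.
\bibitem{CW} Chen, X., Wang, B. {\em Space of Ricci flows (II), Part B: Weak compactness of the flows}, J. Differential Geom. {\bf 116} (2020), 1--123.
\bibitem{CM} Cluckers, R., Miller, D.J. {\em Stability under integration of sums of products of real globally subanalytic functions and their logarithms}, Duke Math. J. {\bf 156} (2011), 311--348.
\bibitem{CGZ} Coman, D., Guedj, V., Zeriahi, A. {\em Extension of plurisubharmonic functions with growth control}, J. Reine Angew. Math. {\bf 676} (2013), 33--49.
\bibitem{CLR} Comte, G., Lion, J.-M., Rolin, J.-P. {\em Nature log-analytique du volume des sous-analytiques}, Illinois J. Math. {\bf 44} (2000), 884--888.
\bibitem{Da} Darvas, T. {\em The Mabuchi completion of the space of K\"ahler potentials}, Amer. J. Math. {\bf 139} (2017), 1275--1313.
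\bibitem{DH} Darvas, T., He, W. {\em Geodesic rays and K\"ahler-Ricci trajectories on Fano manifolds}, Trans. Amer. Math. Soc. {\bf 369} (2017), 5069--5085.
\bibitem{Do} Donaldson, S.K. {\em Stability, birational transformations and the K\"ahler-Einstein problem}, Surv. Differ. Geom. {\bf 17} (2012), 203--228.
\bibitem{vdDM} van den Dries, L., Miller, C. {\em Geometric categories and o-minimal structures}, Duke Math. J. {\bf 84} (1996), 497--540.
\bibitem{Fu} Futaki, A. {\em K\"ahler-Einstein metrics and integral invariants}, Lecture Notes in Math. 1314, Springer, 1988.
\bibitem{HKKP} Haiden, F., Katzarkov, L., Kontsevich, M., Pandit, P. {\em Semistability, modular lattices, and iterated logarithms}, J. Differential Geom. {\bf 123} (2023), 21--66.
\bibitem{HL} Han, J., Li, C. {\em Algebraic uniqueness of K\"ahler-Ricci flow limits and optimal degenerations of Fano varieties}, Geom. Topol. {\bf 28} (2024), 539--592.
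\bibitem{Hi} Hisamoto, T. {\em On the limit of spectral measures associated to a test configuration of a polarized K\"ahler manifold}, J. Reine Angew. Math. {\bf 713} (2016), 129--148.
\bibitem{IN} Ib\'a\~nez N\'u\~nez, A. {\em Refined Harder-Narasimhan filtrations in moduli theory}, arXiv:2311.18050.
\bibitem{Ke} Kempf, G.R. {\em Instability in invariant theory}, Ann. of Math. (2) {\bf 108} (1978), 299--316.
\bibitem{Ko} Koll\'ar, J. {\em Families of varieties of general type}, Cambridge Univ. Press, 2023.
\bibitem{LT} La Nave, G., Tian, G. {\em Soliton-type metrics and K\"ahler-Ricci flow on symplectic quotients}, J. Reine Angew. Math. {\bf 711} (2016), 139--166.
\bibitem{Lam} Lam, S.T. {\em Complete asymptotics of the K\"ahler-Ricci flow on K-semistable Fano manifolds}, arXiv:2612.13494.
\bibitem{Li} Li, C. {\em Yau-Tian-Donaldson correspondence for K-semistable Fano manifolds}, J. Reine Angew. Math. {\bf 733} (2017), 55--85.
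\bibitem{LWX1} Li, C., Wang, X., Xu, C. {\em Quasi-projectivity of the moduli space of smooth K\"ahler-Einstein Fano manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) {\bf 51} (2018), 739--772.
\bibitem{LWX2} Li, C., Wang, X., Xu, C. {\em On the proper moduli spaces of smoothable K\"ahler-Einstein Fano varieties}, Duke Math. J. {\bf 168} (2019), 1387--1459.
\bibitem{LR} Lion, J.-M., Rolin, J.-P. {\em Th\'eor\`eme de pr\'eparation pour les fonctions logarithmico-exponentielles}, Ann. Inst. Fourier {\bf 47} (1997), 859--884.
\bibitem{LST} Liu, Y., Sano, T., Tasin, L. {\em Infinitely many families of Sasaki-Einstein metrics on spheres}, J. Differential Geom. {\bf 130} (2025), 1--26.
\bibitem{MT} McCleerey, N., Tosatti, V. {\em Pluricomplex Green's functions and Fano manifolds}, \'Epijournal G\'eom. Alg\'ebrique {\bf 3} (2019), Art. 9.
\bibitem{PS} Phong, D.H., Sturm, J. {\em Test configurations for K-stability and geodesic rays}, J. Symplectic Geom. {\bf 5} (2007), 221--247.
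\bibitem{ST} \v Se\v sum, N., Tian, G. {\em Bounding scalar curvature and diameter along the K\"ahler Ricci flow (after Perelman)}, J. Inst. Math. Jussieu {\bf 7} (2008), 575--587.
\bibitem{To} Tosatti, V. {\em Blowup behavior of the K\"ahler-Ricci flow on Fano manifolds}, arXiv:1212.6763.
\bibitem{Xu} Xu, C. {\em K-stability of Fano varieties}, Cambridge Univ. Press, 2025.
\bibitem{Zh} Zhang, Q.S. {\em A uniform Sobolev inequality under Ricci flow}, Int. Math. Res. Not. IMRN {\bf 2007}, Art. ID rnm056, and erratum, Art. ID rnm096.
\bibitem{SZ} Zhang, S. {\em Heights and reductions of semi-stable varieties}, Compositio Math. {\bf 104} (1996), 77--105.
\end{thebibliography}
\end{document}
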